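\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{condition}[theorem]{Condition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sd}{\varsigma}
\newcommand{\dd}{\mathfrak{d}}
\newcommand{\ha}{\mathfrak{a}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}

\title{Ground state fluctuation of spherical spin glasses\\ with full replica symmetry breaking}
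\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the spherical Sherrington--Kirkpatrick model with additional even multi-spin interactions, in the phase of full replica symmetry breaking. If the lowest degree above two is $p\ge30$, we prove that the ground state energy, centered at its Parisi value and divided by $N^{(p-3)/(3(p-2))}$, converges in distribution and with all moments. Up to an explicit scale factor, the limit depends only on $p$. It is not a Tracy--Widom law. We identify it through a renormalized maximization problem built from the Airy point process and a Gaussian form of degree $p$.
\end{abstract}

\section{Introduction}

The spherical Sherrington--Kirkpatrick (SSK) model \cite{KTJ} is one of the few spin glasses whose fluctuations are understood below the critical temperature. Its Hamiltonian is a random quadratic form, and its ground state energy is a multiple of the largest eigenvalue. At low temperature the logarithm of the partition function inherits Tracy--Widom fluctuations of order $N^{1/3}$ \cite{BaL}. Lee and Lee \cite{LL} showed that this remains true when the sphere is replaced by a convex radial confinement. These models are solved through the spectrum of one matrix, and they do not break replica symmetry.

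Replica symmetry breaking appears once interactions of higher degree are added. The leading order of the energy is then given by the Crisanti--Sommers formula \cite{CS,Tal}, whose zero-temperature form is proved in \cite{ChS,JT}. Less is known about the next order. For even mixtures, the ground state energy has Gaussian fluctuations of order $\sqrt N$ in an external field and fluctuations of smaller order without one \cite{ChS}. For the pure $p$-spin model with $p\ge3$, which has one step of symmetry breaking, the fluctuations are Gumbel and of order one \cite{SZ}. For full replica symmetry breaking (full RSB), Lacroix-A-Chez-Toine, Fyodorov and Le Doussal \cite{LFD} computed the large deviations by the replica method. They conjectured that the typical fluctuations form new universality classes with anomalous exponents.

There has been recent progress on the corresponding question for the Ising SK model. Aronow and Lopatto \cite{AL} placed the low-temperature variance between $N^{4/15}$ and $N^{7/15}$. The preprints \cite{O1,O2} obtain the scale $N^{1/6}$ and the existence of a limit law at each $\beta>1$, specified through moments of finite systems. We know of no full-RSB model for which the limit has been described by an object independent of the finite systems, or shown to be universal.

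This paper does both for a class of spherical models. Let $H_N$ be the centered Gaussian field on $\R^N$ with covariance $N\xi(\ip{\sigma}{\sigma'}/N)$, and let $M_N$ be its maximum on the sphere $|\sigma|^2=N$. The simplest case of the result is the following.

\begin{theorem}[The $2+p$ model]\label{thm:simple}
Let $p\ge30$ be even and $\xi(t)=t^2/2+c_pt^p$, where $0<c_p<\frac{2(p-3)}{p^2(p-1)}$. Then
\[
c_p^{1/(p-2)}N^{-\frac{p-3}{3(p-2)}}\Bigl(M_N-N\int_0^1\sqrt{\xi''(t)}\,dt\Bigr)\Rightarrow\cX_p ,
\]
and all moments converge. The law of $\cX_p$ is nondegenerate, does not depend on $c_p$, and is not an affine image of a Tracy--Widom or Gumbel law.
\end{theorem}

Thus an arbitrarily weak $p$-spin term changes both the Tracy--Widom exponent and the Tracy--Widom law. Theorem~\ref{thm:simple} is a special case of Theorem~\ref{thm:main}, which allows further interactions and constructs $\cX_p$.

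The proof follows the maximum as the sphere shrinks. On the sphere $|\sigma|^2=qN$ with $q\asymp N^{-1/(3(p-2))}$, the $p$-spin term is just strong enough to mix the top few eigenvectors of the quadratic term. The maximum then has a limit expressed through the Airy process. We show that the rest of the radius adds only a deterministic amount. The main difficulty is precision: the fluctuations are of smaller order than $N^{1/3}$, the accuracy of the finite-size Parisi formula in \cite{AL}, and the comparison must be summable over all radii. We convert a small part of the disorder into hierarchical fields, compute the radial derivative of the resulting functional from two Ward identities, and gain a power over the exponent $1/3$ on each dyadic range of radii.

Several ideas come from earlier work. The interpolation is Guerra's \cite{Gu}. From \cite{AL} we take the device of evaluating it at its own finite-$N$ minimizer, and of controlling overlaps by the Brascamp--Lieb inequality given one Gibbs sample, with averages over quantile windows. Lemma~\ref{lem:BL} is a version of that argument. Building the energy along increasing radii is due to Subag \cite{Su}; see also \cite{HS}. The edge scaling resembles that of the SSK model in a critical external field \cite{BCLW}.

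We treat only even mixtures and zero temperature. The restriction $p\ge30$ comes from the size of the power gained, and we do not expect it to be sharp.

\subsection{Main result}

\begin{condition}[Full RSB]\label{cond}
The function $\xi(t)=t^2/2+\zeta(t)$ is an even polynomial with nonnegative coefficients. The lowest term of $\zeta$ is $c_pt^p$, with $c_p>0$ and $p\ge4$. Moreover $\bigl((\xi'')^{-1/2}\bigr)''<0$ on $(0,1]$.
\end{condition}

This is the strict form of the criterion for full RSB at zero temperature in \cite{ChS}. Set
\[
M_N(q)=\max_{|\sigma|^2=qN}H_N(\sigma),\qquad P(q)=\int_0^q\sqrt{\xi''(t)}\,dt,\qquad \alpha=\frac{p-3}{3(p-2)},
\]
\[
q_N=(c_pN^{1/3})^{-1/(p-2)},\qquad s_N=N^{1/3}q_N=c_p^{-1/(p-2)}N^\alpha,\qquad Y_N(q)=\frac{M_N(q)-NP(q)}{s_N}.
\]
The quadratic part of $H_N$ is $\frac12\ip{\sigma}{W\sigma}$, where $W$ is a GOE matrix with spectral edge $2$. Write its eigenvalues as $2-N^{-2/3}a_k^N$, with $a_1^N<a_2^N<\cdots$. For each $n$, the vector $(a_k^N)_{k\le n}$ converges in law to $(a_k)_{k\le n}$, where $(-a_k)$ is the Airy$_1$ point process \cite{RRV}.

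\begin{definition}[Limiting variational problem]
Let $V(y)=\sum g_{i_1\dots i_p}y_{i_1}\cdots y_{i_p}$, with standard Gaussian coefficients independent of each other and of $(a_k)$. For $T\ge1$, set
\[
\cM_n(T)=\max_{y\in\R^n,\ |y|^2=T}\Bigl(V(y)-\frac12\sum_{k\le n}a_ky_k^2\Bigr)-\frac p2\Bigl(\frac{12n}{\pi^2}\Bigr)^{1/3}T^{p-1}+\frac{p^2(p-1)^2}{8(2p-3)}T^{2p-3}.
\]
\end{definition}

\begin{theorem}[General mixtures]\label{thm:main}
Assume Condition~\ref{cond}.
\begin{enumerate}
\item[(i)] For each $T\ge1$, the limit $\cM(T)=\lim_n\cM_n(T)$ exists in probability, and $Y_N(Tq_N)\Rightarrow\cM(T)$.
\item[(ii)] If $p\ge30$, then $\cM(T)$ converges in distribution as $T\to\infty$. Its limit $\cX_p$ satisfies $Y_N(1)\Rightarrow\cX_p$, with convergence of all moments.
\item[(iii)] Let $p\ge30$ and $\vartheta=\frac{3(p-2)}{2p-3}<\frac32$. There are $c,C>0$ such that, for large $y$,
\[
\Pp(\cX_p>y)\le e^{-cy^{\vartheta}},\qquad e^{-Cy^{2\vartheta}}\le\Pp(\cX_p\le-y)\le e^{-cy^2}.
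\]
\end{enumerate}
In particular, for $p\ge30$ we have $\Var M_N\sim s_N^2\Var\cX_p$ with $\Var\cX_p>0$, and $\E M_N=NP(1)+(\E\cX_p+o(1))s_N$.
\end{theorem}

Throughout, $A\lesssim B$ means $A\le CB$, where $C$ may depend on $\xi$ and on the parameter $\Lambda$ below. We write $A\asymp B$ for bounds in both directions, and $\|\cdot\|$ for the Hilbert--Schmidt norm of a matrix. We use two facts about a convex function $f$ of a standard Gaussian vector, with median $m$ \cite[Theorem 2.1 and the remarks following it]{PV}:
\begin{equation}\label{eq:PV}
\E f\ge m,\qquad \Pp\bigl(f<m-t\,\E(f-m)_+\bigr)\le e^{-ct^2}\quad(t>0).
\end{equation}

\subsection{Organization of the paper}

Section~\ref{sec:rep} sets up the interpolation and states the estimate on one dyadic range of radii. Section~\ref{sec:large} proves that estimate. Section~\ref{sec:edge} treats radii of order $q_N$. Section~\ref{sec:proof} combines the two regimes. The technical estimates are proved in the Appendix.

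\section{Interpolation representation}\label{sec:rep}

Fix $q\in[q_N,1]$. The field $q^{-1}H_N(\sqrt q\,\cdot)$ has covariance function $q^{-2}\xi(q\,\cdot)$. In this section, the next one and the Appendix, the symbols $\xi,\zeta,P,M=M_N$ refer to this rescaled model. Set
\begin{equation}\label{eq:scale}
\eps=c_pq^{p-2},\qquad K=N\eps^3=(q/q_N)^{3(p-2)},\qquad\text{so that}\quad q/\eps=s_NK^{-\alpha}.
\end{equation}
The coefficient of $t^p$ is now $\eps$, and all derivatives of $\zeta$ are $O(\eps)$. By Condition~\ref{cond}, the function $x_*=\xi'''/(2(\xi'')^{3/2})$ satisfies $x_*'(t)\asymp\eps t^{p-4}$. Fix $\Lambda>0$ and $0\le\lambda\le\Lambda\eps K^{-\alpha}$, and put
\[
\psi(\rho)=\lambda^{-1}\log\E e^{\lambda M(\rho)},
\]
read as $\E M(\rho)$ if $\lambda=0$. If $t_\lambda=\sup\{t\le1:x_*(t)\le\lambda\}$, then $\lambda t_\lambda\lesssim N^{-1/3}$.

Consider a kernel $k(R,t)=\tilde k(R,t)-c(t)$ with $c(0)=0$ and $k(1,1)=\xi(1)$. We require $\tilde k(\cdot,0)$ and $\partial_t\tilde k(\cdot,t)$ to be polynomials with nonnegative coefficients. Let $(Z_t)_{t\le1}$ be the polynomial-valued Gaussian process with independent increments and
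\[
\E Z_t(\sigma)Z_t(\sigma')=N\tilde k(\ip{\sigma}{\sigma'}/N,t).
\]
For a finite measure $\mu$ on $[0,1]$, let $x(t)=\lambda+\mu[0,t]$ and $\beta=x(1)$. Set $\Psi_1(h)=\beta^{-1}\log\int e^{\beta h(\sigma)}d\sigma$, where $d\sigma$ is the uniform probability measure on $|\sigma|^2=N$. If $x$ is constant on $[t,t')$, set $\Psi_t(h)=x^{-1}\log\E\exp x\Psi_{t'}(h+Z_{t'}-Z_t)$. Guerra's functional is
\[
G(k,\mu)=\lambda^{-1}\log\E e^{\lambda\Psi_0(Z_0)}-\frac N2\int_0^1x(t)c'(t)\,dt .
\]
As usual, these objects and the formulas below are first obtained for finitely supported $\mu$, and extended by continuity at fixed $N$. Each $\Psi_t$ is convex in $h$. The functional $G$ is convex in $\mu$ at fixed total mass, because $\Psi_0$ is a supremum, over adapted controls, of convex functions of $x$ \cite{AC}.

Expectations involving $\sigma$ refer to the law of $(\sigma,Z)$ with density proportional to
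\begin{equation}\label{eq:law}
\exp\Bigl(\beta Z_1(\sigma)-\int\Psi_t(Z_t)\,d\mu(t)\Bigr)
\end{equation}
relative to $d\sigma$ and the Gaussian law. Let $\cF_t$ be the filtration of $Z$. Two replicas \emph{branch at $t$} if they share $Z$ up to time $t$ and are conditionally independent given $\cF_t$. We write $R_t$ for their overlap. Each moment $\E R_t^j$ is nonnegative and nondecreasing in $t$.

Given a tree of replicas, Gaussian integration by parts in \eqref{eq:law} gives
\begin{equation}\label{eq:ibp}
\E[\mathcal L\,O]=\sum_c\E\bigl[\Cov_0(\mathcal L,Z^c_1(\sigma^c))\,O\bigr].
\end{equation}
Here $\mathcal L$ is linear in the fields, $O$ is a function of the spins, and $\Cov_0$ is the covariance under the untilted Gaussian law. The symbol $\sum_c$ is a signed integral. Each existing replica has weight $\beta$. A new replica leaving an edge at time $v$ has weight $-d\mu(v)$. A new replica leaving a fork at time $t$ has weight $-x(t-)$; an atom of $\mu$ at the fork is counted on both edges above it. It follows that
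\begin{equation}\label{eq:var}
\dot G=-\frac N2\int\E\,\dot k(R_t,t)\,d\mu(t),\qquad\text{respectively}\qquad
\dot G=\frac N2\int_0^1\dot x(t)\,\E\,\partial_tk(R_t,t)\,dt,
\end{equation}
when $k$ is varied with $k(1,1)$ fixed, respectively when $\mu$ is varied with its mass fixed.

Given $\sigma$, the density \eqref{eq:law} is log-concave in $Z$. A rotation invariant function of $(\sigma,Z)$ has a conditional mean that does not depend on $\sigma$. Hence, by the Bakry--\'Emery criterion,
\begin{equation}\label{eq:subg}
\begin{gathered}
\text{an invariant function of $(\sigma,Z)$ that is linear in $Z$ is sub-Gaussian}\\
\text{about its mean, with variance at most its untilted variance.}
\end{gathered}
\end{equation}

\begin{lemma}[Upper bounds]\label{lem:upper}
The following hold for large $N$.
\begin{enumerate}
\item[(a)] $\psi(1)\le NP(1)+CN\lambda^2t_\lambda^3$, with $C$ independent of $\Lambda$.
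\item[(b)] Let $\mu^\circ$ have $x(t)=\max(x_*(t),\lambda)+N^{-1/3}t$ for $t<1$, and any atom at $1$. If $k(R,t)\ge\xi(t)+\xi'(t)(R-t)$, then $G(k,\mu^\circ)\le NP(1)+CN^{1/3}$.
\item[(c)] Let $u=(\xi'')^{1/2}+(\xi'')^{-1/2}$. If $a_1^N>0$, then
\[
\E[M(1)\mid W]-NP(1)\le\frac12\int_0^1\zeta''\bigl[\tr(u-W)^{-1}-N(\xi'')^{-1/2}\bigr]dt .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:var}, $G$ increases if $k$ is replaced by the tangent kernel $\xi(t)+\xi'(t)(R-t)$. Then $Z_t(\sigma)=\ip{z_t}{\sigma}$ and $\Psi_1\le\frac12Nu(1)+|z_1|^2/(2u(1))$ for any $u(1)>0$. The recursion preserves this quadratic form, with $u'=x\xi''$. As long as $u>0$, it gives
\[
G\le\frac N2\int_0^1\Bigl(u+\frac{\xi''}u\Bigr)dt=NP(1)+\frac N2\int_0^1\frac{(u-\sqrt{\xi''})^2}u\,dt .
\]
Take $u(1)=\sqrt{\xi''(1)}$ and note that $(\sqrt{\xi''})'=x_*\xi''$. This proves (b). For (a), use $k=\xi$ and $x=\max(x_*,\lambda)$, and let the atom at $1$ tend to infinity.

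For (c), keep $W$ fixed, linearize only $\zeta$, and take $\lambda=0$, $x=x_*$. The same recursion in each eigendirection, now with $u'=x_*\zeta''$, gives the bound $\frac12\int[Nu+\zeta''\tr(u-W)^{-1}]dt$. The stated $u$ solves this equation, and $u+\zeta''(\xi'')^{-1/2}=2\sqrt{\xi''}$.
\end{proof}

\begin{lemma}[Rough lower bound]\label{lem:rough}
For $K\ge1$, we have $\E M(1)\ge NP(1)-CK^{3/5}/\eps$.
\end{lemma}

The proof is in Appendix~\ref{app:rough}. The next proposition improves any bound of this kind.

\begin{proposition}[One dyadic range]\label{prop}
Let $K$ be large and $K^{-2/3}\le\dd\le K^{-1/3}$. Suppose that $\psi(\rho)-NP(\rho)\gtrsim-\dd K/\eps$ for $\rho\in[\frac12,1]$. Then, for all such $\rho$,
\[
\bigl|\psi(1)-\psi(\rho)-N(P(1)-P(\rho))\bigr|\lesssim\dd^{55/54}K/\eps .
\]
\end{proposition}

\section{Large radius regime, $q\gg q_N$}\label{sec:large}

We assume the hypotheses of Proposition~\ref{prop} and set
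\[
\delta=\dd^{1/52},\qquad\eta=\delta,\qquad\ell=\delta^{14},\qquad b=N^{-1/3},\qquad 0<\theta\le\delta^4 .
\]
Thus $K^{-1}\le\delta^{78}$ and $K/\eps=N\eps^2$. The letter $L$ denotes a fixed power of $\log K$, which may change from line to line. It is smaller than any fixed negative power of $\delta$.

\subsection{Estimate of the interpolation error}

We use the kernel
\[
k(R,t)=\xi(R)-\theta B(R,t),\qquad B(R,t)=\eps(R-t)(R^{p-1}-t^{p-1})+b(R-t)^2\ge0,
\]
with $c(t)=\theta B(0,t)$. The increments of $Z$ then have covariance $N\theta\kappa_t(R)\,dt$, where
\[
\kappa_t(R)=\eps R^{p-1}+w(t)R,\qquad w(t)=(p-1)\eps t^{p-2}+2b,
\]
and $\partial_tk=\theta(\kappa_t(R)-\kappa_t(t))$. By homogeneity and the evenness of $p$, this kernel satisfies the hypothesis of Lemma~\ref{lem:upper}(b). We also have
\begin{equation}\label{eq:B}
w(t)(R-t)^2\lesssim B(R,t)\lesssim(\kappa_t(R)-\kappa_t(t))^2/w(t).
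\end{equation}

Let $\mu_0=\eta w(t)\,dt$. Let $G_\theta$ be the minimum of $G(k,\mu_0+\nu)$ over measures $\nu$ of mass $N^{10}$, and fix a minimizer $\mu=\mu_0+\nu$. The part $\mu_0$ guarantees some mass at every overlap. Since $\beta\ge N^{10}$, we have $G_0=\psi(1)+O(N^{-8})$. By \eqref{eq:var}, for almost every $\theta$,
\begin{equation}\label{eq:sumrule}
\partial_\theta G_\theta=\frac N2\int\E B(R_t,t)\,d\mu(t)\ge0 .
\end{equation}

Put $g(t)=\E\kappa_t(R_t)-\kappa_t(t)$. Let $\Gamma(t)$ be $\int_t^1g$ minus its minimum over $t\in[0,1]$. By \eqref{eq:var} and minimality, $\Gamma$ vanishes on $\supp\nu$. We have $g(1)<0$, so $1\notin\supp\nu$, and $g(0)=0$ because $Z_0$ is even. Therefore
\begin{equation}\label{eq:opt}
\Gamma\ge0\ \text{ and }\ g'\ge-Cw\ \text{ everywhere},\qquad \Gamma=g=0\ \text{ and }\ g'\le0\ \text{ on }\supp\nu .
\end{equation}
The lower bound on $g'$ comes from the monotonicity of the moments of $R_t$.

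Choose $\mu^\circ$ with the same mass as $\mu$. Since $x_*'\asymp\eps t^{p-4}$ and $w\lesssim b$ on $[0,t_\lambda]$, we have $\mu^\circ-\mu_0\ge cw\,dt$. Convexity gives $G(k,\mu^\circ)-G_\theta\ge\frac12N\theta\int\Gamma\,d(\mu^\circ-\mu_0)$. Lemma~\ref{lem:upper}(b) and the hypothesis on $\psi$ now yield
\begin{equation}\label{eq:gamma}
\gamma:=\int_0^1\Gamma w\,dt\lesssim\eps^2\dd/\theta .
\end{equation}

\begin{lemma}\label{lem:conc}
We have
$\displaystyle N\int\E B(R_t,t)\,d\mu\lesssim L\Bigl(N^{1/3}\theta^{-2/3}\eta^{-1/3}+\frac{\eta\,\dd\,N\eps^2}{\max(\theta,\dd)}\Bigr)$.
\end{lemma}

The proof is in Appendix~\ref{app:conc}. From now on $\theta=\delta^4$. Integrating \eqref{eq:sumrule} and using $N^{1/3}\le\dd N\eps^2$, we obtain
\begin{equation}\label{eq:Gpsi}
|G_\theta-\psi(1)|\lesssim L\delta^{53}N\eps^2 .
\end{equation}

We need local versions of Lemma~\ref{lem:conc}. Write
\[
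Q_t=\E R_t,\qquad d_t=1-Q_t,\qquad\sd_t^2=\Var R_t,\qquad \cS=\int_{[1/4,1]}\E(R_t-t)^2d\mu,\qquad \cA(t)=\int_{[t,1]}d_v^2\,d\mu .
\]
Let $A^1_t$ be the Hessian of $\Psi_t$ at $Z_t$ along the perturbations $h(\sigma)=\ip z\sigma/\sqrt N$, and let $\ha_t^2=\E\|A^1_t\|^2$.

\begin{lemma}\label{lem:local}
\begin{enumerate}
\item[(a)] $\cS\lesssim L\eps\delta^{49}$ and $\int_{1/4}^1g^2dt\lesssim\eps^2\delta^{48}$. On $[\frac13,1]$ we have $|g|\lesssim\eps\delta^{16}$ and $|Q_t-t|\lesssim\delta^{16}$.
\item[(b)] The bounds $\sd_t^2\lesssim\delta^{44}$ and $\ha_t^2\lesssim\eps^2\delta^{74}$ hold on $\supp\nu\cap[\frac13,1]$. They also hold on average over each subinterval of $[\frac13,1]$ of length at least $\delta^{16}$.
\item[(c)] $\int_{[1-500\ell,1]}\sd_t^2\,d\mu\lesssim L\eps\delta^{58}$ and $\int_{[0,1/4]}\sd_t\,d\mu\lesssim L\eps\delta^{16}(1+x(\frac14)/\eps)^{1/2}$.
\end{enumerate}
\end{lemma}

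This is also proved in Appendix~\ref{app:conc}. We call $t$ \emph{regular} if the bounds in (b) hold at $t$.

\subsection{Estimate of the radial derivative}

Let $r=\ip{\sigma}{\nabla Z_1(\sigma)}/N$ and $\bar r=\E r$. Define $\tilde x(y)=\lambda+\mu\{v:Q_v\le y\}$, $\chi(y)=\int_y^1\tilde x$, and
\[
F(y)=\bar r(1-y)-\int_y^1\tilde x(z)\bigl[\xi''(z)(z-y)+\xi'(z)-\xi'(y)\bigr]dz,\qquad Y=\frac{F''}{2(\xi'')^{3/2}} .
\]
Then $F(1)=0$, and direct differentiation gives
\begin{equation}\label{eq:F}
F'=-\bar r+2\xi''\chi+\int_y^1\chi\xi''',\qquad F''=\xi'''\chi-2\xi''\tilde x,\qquad dY=\chi\,dx_*-(\xi'')^{-1/2}d\tilde x .
\end{equation}
The following two Ward identities are proved in Appendix~\ref{app:ward}.

\begin{lemma}\label{lem:W1}
We have $\bar r\gtrsim1$ and $\chi\lesssim1$. For $t\in[\frac12,1)$ and $s=\max(1-t,\ell)$, there is $\varphi(t)\asymp\chi(Q_t)$ such that
\begin{equation}\label{eq:W1}
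|F(Q_t)-\theta\varphi(t)g(t)|\lesssim(\eps+x(t-)+\cA(t))\sd_t^2+s\,\ha_t+\eps\delta^6s^3 .
\end{equation}
\end{lemma}

Let $I=[1-200\ell,1-100\ell]$ and $I'=[1-400\ell,1-50\ell]$. Let $\omega$ be the probability measure on $I$ proportional to $w\,du$. Put $\hat\chi_u=\int_{[u,1]}d_v\,d\mu$ and $f(R,v)=\xi'(1)-\partial_Rk(R,v)$.

\begin{lemma}\label{lem:W2}
Suppose that $x\lesssim\eps$ on $I'$, $\mu(I')\lesssim\eps\ell$, and $\cA\lesssim\eps\ell^3$ on $I$. Then
\[
\int\Bigl(\bar r\hat\chi_u-1-\int_{[u,1]}f(Q_v,v)(\hat\chi_u+x(u)d_v)\,d\mu(v)\Bigr)d\omega(u)=O(L\eps^2\delta^{53}).
\]
\end{lemma}

\begin{lemma}[Marginal stability]\label{lem:marginal}
We have $\bar r=2\sqrt{\xi''(1)}+O(L\eps^2\delta^{53})$.
\end{lemma}

\begin{proof}
Where $x(t-)+\cA(t)\lesssim\eps$, the right side of \eqref{eq:W1} is $O(\eps\delta^2s^3)$, at regular points and on average. The definition of $F$ also gives
\begin{equation}\label{eq:chilow}
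1\lesssim\bar r\lesssim\chi(y)+|F(y)|/(1-y).
\end{equation}

\emph{Step 1: the size of $x$.} Let $t_1<t_2$ be regular points of $[\frac12,1)$ with $t_2-t_1\asymp1-t_2\asymp s\ge\ell$ and $\theta|g(t_i)|\lesssim\eps s^2$. Take the second divided difference of $F$ at $Q_{t_1},Q_{t_2},1$. By \eqref{eq:F},
\[
x(t_2)s^2+\cA(t_2)\lesssim\int_{Q_{t_2}}^1(1-y)\tilde x\,dy\lesssim\eps s^2+|F(Q_{t_1})|+|F(Q_{t_2})| .
\]
Insert \eqref{eq:W1}. The terms containing $x$ or $\cA$ carry the factor $\delta^{44}\ll s^2$ and are absorbed on the left. Hence $x(t_2)\lesssim\eps$ and $\cA(t_2)\lesssim\eps s^2$. This applies to any regular points if $s\asymp1$, and to points of $\supp\nu$ for every $s\ge\ell$.

\emph{Step 2: $\supp\nu$ has no long gaps.} Fix a small constant $s_0$. By Step 1, \eqref{eq:W1} and \eqref{eq:chilow}, we have $F(Q_t)=o(\eps)$ and $\chi(Q_t)\asymp1$ at regular points of $[\frac12,1-s_0/20]$. Over a gap of $\supp\nu$ of length $h$, the function $\tilde x$ increases by only $O(\eta\eps h)$. So by \eqref{eq:F}, $Y$ increases at rate $\asymp\eps$ across the gap, up to a total error $O(\eta\eps h)$. Comparing two second divided differences of $F$, we see that $\supp\nu$ meets every interval of length $s_0/10$ in this range.

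We claim that $\supp\nu$ meets $[1-2s,1-s]$ for every $s\in[\ell,s_0]$. The support comes within $O(N^{-5})$ of $1$, because $\int(1-v)^2d\nu\lesssim1$ by Step 1 and the bound on $\cS$. If the claim fails, there is therefore a first gap $(t',t'')$ in $[\frac12,1]$ with $s:=1-t'\ge\ell$ and $1-t''<s/2$. It has $s\le s_0$, and it is preceded by a support point at distance between $2s$ and $4s$ from $1$. By Step 1, $x(t-)+\cA(t)\lesssim\eps$ on $[t',t'']$.

Let $y'=Q_{t'}$ and $y''=Q_{t''}$. Then $F(y')$ and $F(y'')$ are $o(\eps s^3)$. Moreover $\chi\asymp1$ on $[y',y'']$, by \eqref{eq:chilow} at $y'$ and the smallness of $s_0$. Up to $o(\eps s^2)$,
\[
F'(y')=-\int_{y'}^{y''}\frac{y''-y}{y''-y'}F''dy,\qquad F'(y'')=\int_{y'}^{y''}\frac{y-y'}{y''-y'}F''dy .
\]
These are multiples of two weighted averages of $Y$. As $Y$ increases at rate $\asymp\eps$, the second average exceeds the first by at least $c\eps s$. So the first is at most $-c\eps s/2$, or the second is at least $c\eps s/2$.

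In the first case, $F(y)\ge c'\eps s^2(y-y')-o(\eps s^3)$ for $0\le y-y'\le2c's$. Let $J=[t',t'+c's]$. By \eqref{eq:W1}, $\theta\int_Jg_-=o(\eps s^4)$. Since $\Gamma(t')=0\le\Gamma$, we have $\int_Jg\le0$. Therefore $\theta\int_J|g|=o(\eps s^4)$. Using \eqref{eq:W1} again gives $\int_J|F(Q_t)|\,dt=o(\eps s^4)$. This contradicts the lower bound on $F$, since $Q_t=t+o(s)$.

In the second case, $F(y)\le-c'\eps s^2(y''-y)+o(\eps s^3)$ near $y''$. The same argument applies on $J=[t''-c's,t'']$, where $\int_Jg\ge0$. The claim follows.

\emph{Step 3: the profile near $1$.} Steps 1 and 2 give $F(Q_t)=O(\eps\ell^3)$ at support points with $1-t\asymp\ell$. Choose three separated such points on each side of $I'$. Their second divided differences show that an average of $Y$ on each side is $O(\eps\ell)$. Since $dY\le C\eps\,dy$, we get $Y=O(\eps\ell)$ between the two triples. Consequently, for $y$ within $\ell$ of $I'$,
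\begin{equation}\label{eq:Fsmall}
F''=O(\eps\ell),\qquad F'=O(\eps\ell^2),\qquad F=O(\eps\ell^3),\qquad\chi\asymp1,
\end{equation}
and $\mu(I')\lesssim\eps\ell$ by \eqref{eq:F}. Let $u\in I$. From $F(1)=0$ and \eqref{eq:Fsmall}, we have $\int_{Q_u}^1(1-y)F''dy=O(\eps\ell^3)$. By \eqref{eq:F}, this gives $\int_{Q_u}^1(1-y)(\tilde x(y)-x(u))\,dy\lesssim\eps\ell^3$, and so $\cA(u)\lesssim\eps\ell^3$.

Since $\hat\chi_u=\chi(Q_u)-x(u-)d_u$, Taylor expansion of \eqref{eq:F} turns \eqref{eq:Fsmall} into
\begin{equation}\label{eq:near}
\bar r=2\xi''(1)\hat\chi_u+O(\eps\ell^2),\qquad 2\xi''(1)x(u)=\xi'''(1)\hat\chi_u+O(\eps\ell)\qquad(u\in I).
\end{equation}
Finally, \eqref{eq:W1} gives $\theta\int_{I'}|g|\lesssim\eps\ell^4$. As $I'$ meets $\supp\nu$, we have $\Gamma\lesssim\eps\delta^{52}$ on $I'$.

\emph{Step 4.} Apply Lemma~\ref{lem:W2}, with
\[
f(Q_v,v)=\xi''(1)d_v-\tfrac12\xi'''(1)d_v^2+O(\eps d_v^3)+\theta g(v)+O\bigl(\theta\eps\,\E(R_v-v)^2\bigr).
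\]
The first three terms contribute
\[
\xi''(1)\hat\chi_u^2+\bigl(\xi''(1)x(u)-\tfrac12\xi'''(1)\hat\chi_u\bigr)\cA(u)+O(\eps\ell\cA(u))=\xi''(1)\hat\chi_u^2+O(\eps^2\ell^4).
\]
The last term contributes $O(\theta\eps\cS)$. In the term $\theta g$ we may replace $d_v$ by $1-v$ at the same cost. Since $g=0$ on $\supp\nu$, what remains is
\[
\theta\eta\int_u^1g\,w\,(\hat\chi_u+x(u)(1-v))\,dv=O\Bigl(\theta\eta\bigl(\eps\Gamma(u)+\eps\Gamma(1)+\gamma\bigr)\Bigr)=O(\eps^2\delta^{53}).
\]
Here we integrated by parts and used $\Gamma(1)\lesssim N^{-5}$.

Let $\bar\chi=\int\hat\chi_u\,d\omega$. By \eqref{eq:near}, $\hat\chi_u=\bar\chi+O(\eps\ell^2)$. We have thus shown that
\[
\bar r=1/\bar\chi+\xi''(1)\bar\chi+O(L\eps^2\delta^{53}).
\]
Comparison with \eqref{eq:near} gives $\bar\chi=\xi''(1)^{-1/2}+O(\eps\ell^2)$. This is the minimum point of $1/\bar\chi+\xi''(1)\bar\chi$, so the resulting error in $\bar r$ is $O(\eps^2\ell^4)$.
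\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop}]
Define $G_\theta(\rho)$ with the same $k$ and $\mu_0$, on the sphere $|\sigma|^2=\rho N$ and the time interval $[0,\rho]$. Rescaling to $\rho=1$ changes $\eps$, $\eta$, $\lambda$ and the mass of $\nu$ by bounded factors. So all the preceding estimates apply at each $\rho\in[\frac12,1]$.

The function $G_\theta(\rho)$ is Lipschitz. At points of differentiability, its derivative may be computed with the minimizing $\nu$ held fixed. Changing the radius contributes $N\bar r/2$, where $\bar r$ refers to the rescaled model. Extending the time interval contributes $\frac N2\beta\,\partial_tk(\rho,\rho)=0$. The change of $\beta$ contributes $O(N^{-1})$, since $\partial_\beta\Psi_1$ is $\beta^{-2}$ times a relative entropy of mean $O(N\log N)$. By Lemma~\ref{lem:marginal},
\[
G_\theta'(\rho)=N\sqrt{\xi''(\rho)}+O(L\delta^{53}N\eps^2).
\]
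Integrate, use \eqref{eq:Gpsi} at both ends, and note that $L\delta^{53}\lesssim\dd^{55/54}$.
\end{proof}

\section{Edge regime, $q\asymp q_N$}\label{sec:edge}

At these radii, the eigenvectors far from the edge contribute only a deterministic shift. The notation in this section is local.

\begin{lemma}\label{lem:edge}
Let $\zeta$ be an even polynomial of bounded degree with nonnegative coefficients, $\zeta(0)=0$ and $\zeta(1)\asymp1$. Let $V$ be the centered Gaussian field on $\R^n$ with covariance $\zeta(\ip y{y'})$, and let $a_k\asymp k^{2/3}$ be deterministic. Let $\mathsf M_j$ be the maximum of $V(y)-\frac12\sum a_ky_k^2$ over unit vectors supported on the first $j$ coordinates. Then, for $n/2\le n'<n$,
\[
\Bigl\|\mathsf M_n-\mathsf M_{n'}-\frac{\zeta'(1)}2\sum_{n'<k\le n}\frac1{a_k}\Bigr\|_{L^2}\lesssim n^{-1/200}.
\]
\end{lemma}

\begin{proof}
Let $\mathsf B=(n',n]$ and $m=\lfloor n^{0.3}\rfloor$. Let $\tilde a_k=a_k/\tau$ on $\mathsf B$, with $\tau\in[n^{-2},1]$, and $\tilde a_k=a_k$ elsewhere. Let $z$ have independent centered Gaussian entries with variances $s_k$. We take $s_k=n^{-0.32}$ for $k\le m$, $s_k=s\in[0,1]$ on $\mathsf B$, and $s_k=0$ otherwise. Consider
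\[
\mathcal E(y)=V(y)+\ip zy-\tfrac12\sum\tilde a_ky_k^2,\qquad \mathsf M(\tau,s)=\max_{|y|=1}\mathcal E .
\]
The entries $z_{\le m}$ change the maximum by $O(n^{-1/100})$ in $L^2$. With this error, $\mathsf M(1,0)=\mathsf M_n$ and $\mathsf M(n^{-2},1)=\mathsf M_{n'}$.

We may replace the maximum by the free energy at $\beta=n^{30}$. Let $y,y'$ be independent Gibbs samples, $R=\ip y{y'}$ and $\Delta y=y-y'$. The pointwise bounds below fail with probability smaller than any power of $n$.

\emph{Step 1: leading order.} We have
\begin{equation}\label{eq:lead}
\mathsf M(\tau,s)=\tfrac12\sum_k(\zeta'(1)+s_k)/\tilde a_k+O(n^{1/6}).
\end{equation}
For the upper bound on the mean, use $\zeta(1)-\zeta(R)\le\zeta'(1)(1-R)$ and the Sudakov--Fernique inequality with a common drift \cite{Vi}. This replaces $V$ by a linear field of variance $\zeta'(1)$; then drop the constraint $|y|=1$. For the lower bound, take $\sqrt{1-|v|^2}\,e_1+v$, with $v_k=(\partial_kV(e_1)+z_k)/\tilde a_k$ for $k>\sqrt n$ and $v_k=0$ otherwise. Here $|v|^2\lesssim n^{-1/6}$, and the terms of $V$ that are nonlinear in $v$ are centered given $v$. Gaussian concentration then gives \eqref{eq:lead}.

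Apply \eqref{eq:lead} with $\tilde a_k$ lowered by $\frac12\min(\tilde a_k,m^{2/3})$. This gives $m^{2/3}|y_{>m}|^2\lesssim n^{1/6}$, that is, $|y_{>m}|^2\lesssim n^{-1/30}$. Let $r=\ip y{\nabla\mathcal E(y)}$. Applying \eqref{eq:lead} to $\mathcal E\pm n^{-1/12}V$ and to $\mathcal E\pm n^{-1/12}r$ gives
\begin{equation}\label{eq:Vr}
V(y)=\zeta'(1)\sum\tilde a_k^{-1}+O(n^{1/4}),\qquad r=\zeta''(1)\sum\tilde a_k^{-1}+O(n^{1/4}).
\end{equation}

On the unit ball, $\nabla V$ and the operator norm of $\nabla^2V$ are $O(\sqrt n)$. The samples satisfy $(\tilde a_k+r)y_k=\partial_kV(y)+z_k$, up to a vector of norm $n^{-5}$. Hence $u=(\tilde a_ky_k)_{k\in\mathsf B}$ obeys
\begin{equation}\label{eq:slave}
u=\nabla_{\mathsf B}V(y_{\le m})+z_{\mathsf B}+O(n^{1/2-1/60}),\qquad|\Delta u|\lesssim\sqrt n\,|\Delta y|+n^{-5}.
\end{equation}
For fixed $y_{\le m}$, the entries of $\nabla_{\mathsf B}V(y_{\le m})$ are independent Gaussians. Take a union bound over a net in $\R^m$. It shows that
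\[
U_1=\sum_{\mathsf B}u_ky_k/a_k\qquad\text{and}\qquad U_2=s^{-1/2}\sum_{\mathsf B}z_ky_k/a_k
\]
are within $O(n^{-1/3-1/60})$ of deterministic numbers of size $O(n^{-1/3})$.

\emph{Step 2: a cancellation.} Integration by parts in $z_{\le m}$ gives
\[
\beta\,\E|\Delta y_{\le m}|^2=2n^{0.32}\,\E\ip{z_{\le m}}y\lesssim n^{0.31}.
\]
Integration by parts in $V$ gives $\beta\,\E(\zeta(1)-\zeta(R))=\E V(y)\lesssim n^{1/3}$. Since $|y_{>m}|^2\lesssim n^{-1/30}$, we have $1-R\lesssim\zeta(1)-\zeta(R)+|\Delta y_{\le m}|^2$ and $(1-R)^2\lesssim|\Delta y_{\le m}|^2+n^{-1/30}(1-R)$. Thus
\begin{equation}\label{eq:jump}
\beta\,\E(1-R)\lesssim n^{1/3},\qquad\beta\,\E(1-R)^2\lesssim n^{0.31}.
\end{equation}

Let $J$ be a function of the standard Gaussian coefficients of $V$, with $L^2$ norm and Lipschitz constant at most one. Then $|J|\le\log^2n$ outside a negligible event. Put $\Theta=\beta(\zeta'(1)-\zeta'(R))\ge0$. We have
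\[
\Theta=\frac{\zeta''(1)}{\zeta'(1)}\beta(\zeta(1)-\zeta(R))+O(\beta(1-R)^2),\qquad \E JV(y)=\beta\,\E J(\zeta(1)-\zeta(R))+O(1).
\]
So \eqref{eq:Vr} and \eqref{eq:jump} give $\E J(\Theta-r)=O(n^{0.31}\log^2n)$, while $\E\Theta+\E|r|\lesssim n^{1/3}$. By the concentration of $U_i$,
\begin{equation}\label{eq:cancel}
\E J(\Theta-r)U_i=O(n^{-1/100}),\qquad i=1,2.
\end{equation}

\emph{Step 3: the derivatives.} Let $\Sigma=\sum_{\mathsf B}a_k^{-1}$; all sums below are over $\mathsf B$. Substitute $u_k=z_k+\partial_kV-ry_k$, integrate by parts in $V$, and symmetrize in $y,y'$. The terms in which $J$ is differentiated are $O(\sqrt s\,n^{-1/6})$. We get
\begin{equation}\label{eq:uz}
\E J\sum u_kz_k/a_k=s\Sigma\,\E J+\sqrt s\,\E J(\Theta-r)U_2+O(\sqrt s\,n^{-1/6})=s\Sigma\,\E J+O(\sqrt s\,n^{-1/100}).
\end{equation}
For $s=1$, the same steps give
\[
\E J\sum\frac{u_k^2}{a_k}=\E J\sum\frac{u_kz_k}{a_k}+\E J(\Theta-r)U_1+\frac\beta2\,\E J\zeta'(R)\sum\frac{\Delta u_k\Delta y_k}{a_k}+O(n^{-1/6}).
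\]
Replacing $\zeta'(R)$ by $\zeta'(1)$ costs $O(n^{0.31-1/3}\log^2n)$, by \eqref{eq:slave} and \eqref{eq:jump}. Integration by parts in $z_{\mathsf B}$ shows that $\frac\beta2\E J\sum\Delta u_k\Delta y_k/a_k$ equals the left side of \eqref{eq:uz}. Hence
\[
\E J\sum u_k^2/a_k=(1+\zeta'(1))\Sigma\,\E J+O(n^{-1/100}).
\]

The $\tau$-derivative of the free energy is the Gibbs average of $\frac12\sum u_k^2/a_k$. At $\tau=1$, its $s$-derivative is the Gibbs average of $\frac1{2s}\sum u_kz_k/a_k$. Integrating from $(n^{-2},1)$ to $(1,1)$ and then to $(1,0)$ gives $\E JD=O(n^{-1/100})$, where $D=\mathsf M_n-\mathsf M_{n'}-\frac12\zeta'(1)\Sigma$. Finally take $J=D/(C+\|D\|_{L^2})$.
\end{proof}

\section{Proof of the main results}\label{sec:proof}

We return to the original $\xi$. Let $\mathcal N(u)=\#\{k:a_k^N\le u\}$, and let $n_N(u)$ be the corresponding count for the semicircle law. Then $n_N(u)\lesssim u_+^{3/2}$ and $n_N(u)\to\frac2{3\pi}u_+^{3/2}$. Uniformly in $u$ and $N$,
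\begin{equation}\label{eq:count}
|\E\mathcal N(u)-n_N(u)|\lesssim1,\qquad\Var\mathcal N(u)\lesssim1+n_N(u).
\end{equation}
For the GUE, the first bound is the theorem of \cite{GT}, and the second holds because the process is determinantal. They pass to the GOE by Cauchy interlacing and \cite{FR}: every second point in the union of independent GOE spectra of sizes $N$ and $N+1$ forms a GUE spectrum.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
(i) Let $q=Tq_N$. In the eigenbasis of $W$,
\[
\frac{M_N(q)-qN}{s_N}=\max_{|y|=1}\Bigl(V_N(y)-\frac T2\sum_ka_k^Ny_k^2\Bigr).
\]
Here $V_N$ is independent of $W$, with covariance function $\zeta_N(t)=N\zeta(qt)/s_N^2\to T^pt^p$. Apply Chebyshev's inequality to \eqref{eq:count} at dyadic values of $u$. It shows that $a_k^N-a_1^N+1\asymp k^{2/3}$ for all $k$, with random constants that are tight in $N$. Conditionally on $W$, we may thus apply Lemma~\ref{lem:edge} repeatedly to reduce the dimension from $N$ to $n$. This adds the term $\frac{\zeta_N'(1)}{2T}\sum_{n<k\le N}1/a_k^N$. The error tends to zero in probability as $N\to\infty$ and then $n\to\infty$.

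We have $\int u^{-1}dn_N(u)=N^{1/3}$ and $\E|\mathcal N(u)-n_N(u)|\lesssim1+u^{3/4}$. Hence, with the same type of error,
\[
\sum_{n<k\le N}1/a_k^N=N^{1/3}-(12n/\pi^2)^{1/3}.
\]
Now $s_NN^{1/3}\zeta_N'(1)/(2T)=N\zeta'(q)/2$, and
\[
NP(q)=qN+\frac N2\zeta'(q)-\Bigl(\frac{p^2(p-1)^2}{8(2p-3)}T^{2p-3}+o(1)\Bigr)s_N .
\]
For fixed $n$, the $n$-dimensional maximum converges in law. So $Y_N(Tq_N)$ is approximated in law by $\cM_n(T)$. The bounds \eqref{eq:count} pass to the Airy process, and the same argument shows that $\cM_n(T)$ is Cauchy in probability.

(ii) Fix $\Lambda\ge0$. Let $\phi_N(q)=\Lambda^{-1}\log\E e^{\Lambda Y_N(q)}$, read as $\E Y_N(q)$ if $\Lambda=0$. By \eqref{eq:scale}, $\phi_N(q)$ equals $\eps K^{-\alpha}(\psi(1)-NP(1))$ in the model rescaled from radius $q$, with $\lambda=\Lambda\eps K^{-\alpha}$. Lemmas~\ref{lem:upper}(a) and \ref{lem:rough} give $-CK^{3/5-\alpha}\le\phi_N(q)\le C$.

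Suppose that $\phi_N\gtrsim-K^{d-\alpha}$ on $[q_N,1]$, for some $d\in[\frac13,\frac35]$. Proposition~\ref{prop} with $\dd=K^{d-1}$ bounds the oscillation of $\phi_N$ on $[q/2,q]$ by $CK^{d'-\alpha}$ for large $K$, where $d'=1-\frac{55}{54}(1-d)$. Summing over dyadic ranges, we may replace $d$ by $\max(d',\frac13)$. After finitely many steps, $d=\frac13$. Then $d'=\frac{26}{81}$, which is less than $\alpha$ exactly when $p>29$. Summing once more,
\begin{equation}\label{eq:cauchy}
|\phi_N(1)-\phi_N(Tq_N)|\le C_\Lambda T^{-c}\qquad(T\ge1,\ N\text{ large}).
\end{equation}

In particular, the means and all positive exponential moments of $Y_N(1)$ and $Y_N(Tq_N)$ are bounded, uniformly in $T$ for large $N$. These variables are convex functions of the disorder. By \eqref{eq:PV}, they have uniformly sub-Gaussian lower tails. So (i) gives $\phi_N(Tq_N)\to\Lambda^{-1}\log\E e^{\Lambda\cM(T)}$, and the family $\cM(T)$ is tight. By \eqref{eq:cauchy}, $\lim_N\E e^{\Lambda Y_N(1)}$ and $\lim_T\E e^{\Lambda\cM(T)}$ exist and agree for every $\Lambda>0$. A law is determined by a finite Laplace transform on $(0,\infty)$. Hence both families converge to the same law, and the tail bounds give convergence of moments.

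(iii) The sub-Gaussian lower tail was just proved. Lemma~\ref{lem:upper}(a) gives $\log\E e^{\Lambda\cX_p}\le C\Lambda^{1/\alpha}$, with $C$ independent of $\Lambda$. This yields the upper tail bound, since $\vartheta=1/(1-\alpha)$.

For the remaining bound, condition on $E_z=\{a_1^N\ge z\}$, with $z$ large and fixed. In Lemma~\ref{lem:upper}(c), put $m(t)=N^{2/3}(u(t)-2)\asymp(t/q_N)^{2(p-2)}$. The density of the ordered eigenvalues is log-supermodular, so increasing and decreasing functions of them are negatively correlated \cite{KR}. With \eqref{eq:count}, this gives
\[
\E\Bigl[\sum_k\frac1{m+a_k^N}\Bigm|E_z\Bigr]\le\E\sum_k\frac1{m+\max(a_k^N,z)}\le\int\frac{dn_N(a)}{m+a}-c\sqrt z\,\mathbf 1_{m\le z}+\frac C{m+z}.
\]
The integral equals $N^{1/3}(\xi'')^{-1/2}$. Also $N^{2/3}\zeta''(t)\,dt\asymp s_NT^{p-2}dT$ for $t=Tq_N$. Therefore
\[
\E[Y_N(1)\mid E_z]\le C-cz^{(2p-3)/(2p-4)}=C-cz^{3/(2\vartheta)} .
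\]
With $y=\frac c4z^{3/(2\vartheta)}$, the Cauchy--Schwarz inequality gives $\Pp(Y_N(1)\le-y)\gtrsim\Pp(E_z)^2$. The Tracy--Widom left tail \cite{RRV} gives $\lim_N\Pp(E_z)\ge e^{-Cz^3}$, which completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:simple}]
The bound on $c_p$ is equivalent to $2\xi''\xi''''>3(\xi''')^2$ on $(0,1]$, which is Condition~\ref{cond}. So Theorem~\ref{thm:main} applies. By part (iii), the left tail of $\cX_p$ has exponent between $2$ and $2\vartheta<3$. The tails of a Tracy--Widom law have exponents $3$ and $3/2$, and those of a Gumbel law are doubly exponential and exponential. None of these is compatible with the left tail of $\cX_p$.
\end{proof}

\appendix
\section{Auxiliary proofs and technical estimates}

\subsection{Proof of Lemma~\ref{lem:rough}}\label{app:rough}

We use the ascent of \cite{Su}, including the gradient at each step. Let $m=\lceil C K^{1/5}\rceil$. Divide $[0,1]$ into $m$ equal steps, and repeatedly halve the last one until it is shorter than $1/N$. Call the endpoints $t_j$ and the lengths $l_j$.

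Start at $\sigma_0=0$. Let $\sigma_{j+1}=\sigma_j+v_j$, where $v_j$ maximizes the second-order Taylor polynomial of $H_N$ at $\sigma_j$ over vectors with $|v_j|^2=Nl_j$ that are orthogonal to the earlier steps. On this orthogonal complement, the homogeneous parts of $H_N(\sigma_j+\cdot)$ of degree at least three are independent of everything used so far. This has three consequences.
\begin{itemize}
\item The Hessian is a compression, of codimension $j$, of a GOE matrix with variance parameter $\xi''(t_j)$.
\item By the stationarity of $v_{j-1}$, the gradient is an isotropic Gaussian vector independent of the Hessian. Its entries have variance $e_j=\xi'(t_j)-\xi'(t_{j-1})-\xi''(t_{j-1})l_{j-1}\lesssim\eps l_j^2$, with $e_0=0$.
\item The Taylor remainders are martingale differences of total variance $O(N\eps)=O(K/\eps^2)$.
\end{itemize}
Step $j$ therefore gains $Nl_j\sqrt{\xi''(t_j)}\max_{|v|=1}\bigl(h\ip{\mathsf g}v+\frac12\ip v{W'v}\bigr)$. Here $h^2=e_j/(l_j\xi''(t_j))$, $\mathsf g$ has entries of variance $1/N$, and $W'$ is the normalized Hessian.

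Let $\Delta_j=C_0(h^4+(j+1)^{4/3}N^{-2/3})$ and $y=h(2-W')^{-1}\mathbf 1_{W'\le2-\Delta_j}\mathsf g$. Use \eqref{eq:count}, interlacing and Chebyshev's inequality. Outside an event of probability $C/(N\Delta_j^{3/2})$, we have $|y|\le1$, $h\ip{\mathsf g}y\ge h^2-C\Delta_j$, and $W'$ has an eigenvalue above $2-\Delta_j$. Complete $y$ to a unit vector with a corresponding eigenvector, signed to have nonnegative inner product with $\mathsf g$. The maximum is then at least $1+h^2/2-C\Delta_j$.

For large $C_0$, the failure probabilities sum to less than $1/4$. Concavity of the square root gives
\[
\int_{t_j}^{t_{j+1}}\sqrt{\xi''}\le l_j\sqrt{\xi''(t_j)}+\frac{e_{j+1}}{2\sqrt{\xi''(t_j)}}.
\]
So with probability greater than $1/2$,
\[
M(1)\ge NP(1)-C\bigl(N\eps^2m^{-2}+N^{1/3}m^{4/3}+K^{1/2}/\eps\bigr)\ge NP(1)-CK^{3/5}/\eps .
\]
The lemma follows from \eqref{eq:PV}. \qed

\subsection{Overlap concentration}\label{app:conc}

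Fix $t$ and let $\hat\sigma=\sigma/\sqrt N$. Set $\Phi=(\sqrt\eps\,\hat\sigma^{\otimes(p-1)},\sqrt{w(t)}\,\hat\sigma)$, so that $\ip{\Phi(\sigma)}{\Phi(\sigma')}=\kappa_t(R)$. Let $m_v$ and $C_v$ be the mean and covariance of $\Phi$ given $\cF_v$. Let $A_v$ be the Hessian of $\Psi_v$ along linear functions of $\Phi$. Differentiating the recursion gives
\begin{equation}\label{eq:hess}
A_v=x(v)C_v+\int_{(v,1]}\E[C_{v'}\mid\cF_v]\,d\mu(v').
\end{equation}
The martingale $m_v$ is the gradient of $\Psi_v$. For $w(v)\asymp w(t)$, It\^o's formula therefore gives
\begin{equation}\label{eq:ito}
\partial_v\E|m_v|^2\gtrsim N\theta\,\E\|A_v\|^2,\qquad \E|m_{v'}|^2-\E|m_v|^2\lesssim w(t)(v'-v)+g(v')-g(v)+|g(v')-g(v)| .
\end{equation}
In the second bound, $v<v'$ and $w(v')\asymp w(t)$; it follows from the definition of $g$. By \eqref{eq:opt}, we get $\E\|A_v\|^2\lesssim w(v)/(N\theta)$ on $\supp\nu$.

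\begin{lemma}\label{lem:BL}
Let $\pi_\pm\le\mu$ be nonzero measures supported on $[t_-,t]$ and $[t,t_+]$, with masses $|\pi_\pm|$. Then
\[
\Var\kappa_t(R_t)\lesssim\bigl(\E|m_{t_+}|^2-\E|m_{t_-}|^2\bigr)^2+\sum_\pm\frac1{|\pi_\pm|^2}\int\frac{\E\|A_v\|^2}{x(v)}\,d\pi_\pm+\frac{\E\|A_t\|^2}{x(t)^2}.
\]
The measure $\pi_+$ may be omitted if $m_{t_+}$ is replaced by $\Phi$.
\end{lemma}

\begin{proof}
Let $U_\pm$ be the average of $|\Phi-m_v|^2$ under $\pi_\pm$, with $U_+=0$ if $\pi_+$ is omitted. Given $\sigma$, the Hessian of the negative log-density of $Z$ dominates $\int\nabla^2\Psi_v\,d\mu$. The gradient of $|\Phi-m_v|^2$ is $-2\nabla^2\Psi_v(\Phi-m_v)$. The Brascamp--Lieb inequality $\Var f\le\E\ip{\nabla f}{(\mathrm{Hess})^{-1}\nabla f}$ \cite{BrL}, the Cauchy--Schwarz inequality and rotation invariance give
\[
\Var U_\pm\le\frac4{|\pi_\pm|^2}\int\E\tr(A_vC_v)\,d\pi_\pm\le\frac4{|\pi_\pm|^2}\int\frac{\E\|A_v\|^2}{x(v)}\,d\pi_\pm .
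\]
Let $\mathfrak b^2=\Var U_++\Var U_-+(\E U_--\E U_+)^2$, and let $\mathsf e$ be the $\pi_-$-average of $|m_t-m_v|^2$. By the martingale property,
\[
\E[U_+\mid\cF_t]\le|\Phi|^2-|m_t|^2=\E[U_-\mid\cF_t]-\mathsf e .
\]
Since $|\Phi|$ is constant and $\mathsf e\ge0$, both $\Var|m_t|^2$ and $\E\mathsf e^2$ are $O(\mathfrak b^2)$. Let $\bar m$ be the $\pi_-$-average of $m_v$. Then $U_--\E[U_-\mid\cF_t]=-2\ip{\Phi-m_t}{\bar m}$, so $\E\ip{\bar m}{C_t\bar m}\le\mathfrak b^2$. Also $\ip{m_t-\bar m}{C_t(m_t-\bar m)}\le\mathsf e\|C_t\|$. To conclude, use \eqref{eq:hess} and
\[
\Var\kappa_t(R_t)=\Var|m_t|^2+2\E\ip{m_t}{C_tm_t}+\E\|C_t\|^2.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:conc}]
Let $\mathcal Q=N^{1/3}\theta^{-2/3}\eta^{-1/3}$. Monotonicity of the even moments of $R_t$ gives
\begin{equation}\label{eq:mono}
\E B(R_t,t)\lesssim w(t')t'^2+\E B(R_{t'},t')\qquad(t\le t').
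\end{equation}

\emph{The measure $\mu_0$.} If $|g(t)|\le Cw(t)t$, then \eqref{eq:opt} shows that $g$ keeps its sign and size on an adjacent interval of length $c|g(t)|/w(t)$. This interval lies to the right if $g>0$ and to the left if $g<0$. Thus $g(t)^2\lesssim w(t)\Gamma(t)$. Otherwise $g(t)>0$, and we choose $t'>t$ with $w(t')t'=cg(t)$. Then $g\ge g(t)/2$ on $[t,2t']$, so $g(t)^2t'\lesssim\gamma$. On a dyadic range $t\asymp\tau$, we therefore have
\[
\int g^2\,dt\lesssim\gamma,\qquad |g|\lesssim w\tau+\sqrt{\gamma/\tau}.
\]

Let $h=(N\theta\eta^2w^3\tau)^{-1/3}$, and suppose that $h\le\tau/4$. Apply Lemma~\ref{lem:BL} with $\pi_\pm$ the restrictions of $\mu_0$ to $[t-h,t]$ and $[t,t+h]$, omitting $\pi_+$ if $t+h>1$. We have $x\gtrsim\eta w\tau$, and \eqref{eq:ito} bounds $\int\E\|A_v\|^2dv$ by $C(w\tau+\sqrt{\gamma/\tau})/(N\theta)$. Hence
\[
\int_{t\asymp\tau}\E(\kappa_t(R_t)-\kappa_t(t))^2dt\lesssim\tau w^2h^2+\gamma+wh^2\bigl(w\tau+\sqrt{\gamma/\tau}\bigr)\lesssim\tau w^2h^2+\gamma .
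\]
By \eqref{eq:B}, this range contributes $O(\mathcal Q\tau^{1/3}+N\eta\gamma)$.

The condition $h\le\tau/4$ holds above a threshold $\tau_1\gtrsim K^{-1/4}$, so there are $O(L)$ such ranges. The times below $\tau_1$ obey the same bound, by \eqref{eq:mono} with $t'\in[\tau_1,2\tau_1]$. In all cases the contribution of $\mu_0$ is also $O(N\eta\eps^2)$, which is $O(\mathcal Q)$ if $\tau_1\gtrsim1$. Together with \eqref{eq:gamma}, this gives the required bound for $\mu_0$.

\emph{The measure $\nu$.} Order the mass of $\mu$ by $t$, splitting atoms, so that each element of mass has a \emph{level} in $(\lambda,\beta]$. Let $X_0=(\eta/N\theta)^{1/3}$. A \emph{block} is the part of $\nu$ with level in $(X,2X]$, where $X=2^jX_0$ and $j\ge0$, and with $w(t)$ in a given dyadic range. Let $l$ be the length of the time interval that it spans.

Cut the block into at most $1+l/h$ cells of time length at most $h$. In a cell, take for $\pi_\pm$ the mass of $\nu$ on the two sides of the given element. If the smaller of these masses is $y$, Lemma~\ref{lem:BL} and \eqref{eq:ito} give
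\[
\Var\kappa_t(R_t)\lesssim w^2h^2+\min\bigl(\eps^2,\,w/(N\theta Xy)\bigr).
\]
Integrate over $y$, sum over the cells and take $h^3=l/(N\theta wX^2)$. With $L_X=\log K+\log_+(X/\eps)$,
\begin{equation}\label{eq:block}
\int_{\rm block}\Var\kappa_t(R_t)\,d\nu\lesssim L_X\Bigl(\frac w{N\theta X}+\frac{l^{2/3}w^{4/3}}{(N\theta)^{2/3}X^{1/3}}\Bigr).
\end{equation}

Since $g=0$ on $\supp\nu$, the block contributes at most $N/w$ times this amount. We have $1/(\theta X_0)=\mathcal Q$. Also $X\gtrsim\eta wl$, because of the mass of $\mu_0$ below the end of the block. So each block contributes $O(L_X\mathcal Q)$, with geometric decay once $X$ exceeds $\max(\eps,X_0)$. The total is $O(L\mathcal Q)$.

Finally, compare the levels below $X_0$ with those in $(X_0,2X_0]$ by \eqref{eq:mono}. The latter have $\eta w(t')t'\lesssim X_0$. The additional contribution is thus $O(NX_0^2/\eta)=O(\mathcal Q)$. If $2X_0>\beta$, the same bound is trivial.
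\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:local}]
Here $\gamma\lesssim\eps^2\delta^{48}$, and on $[\frac15,1]$ we have $w\asymp\eps$ and $x\gtrsim\eta\eps$. The bound on $\cS$ follows from Lemma~\ref{lem:conc} and \eqref{eq:B}. The inequality $g^2\lesssim\eps\Gamma$ gives the $L^2$ bound on $g$. If $|g(t)|=\eps h$, then $\Gamma\gtrsim\eps h^2$ on an interval of length $ch$, so $h\lesssim\delta^{16}$.

Since $\|A^1_v\|\le\|A_v\|/w$ and $1/(N\theta\eps)\le\eps^2\delta^{74}$, the bounds on $\ha_t$ follow from \eqref{eq:ito}. Apply Lemma~\ref{lem:BL} with $\mu_0$-windows of length $h=\delta^{28}$, and use $w^2\sd_t^2\le\Var\kappa_t(R_t)$. The increment of the monotone function $\E|m_v|^2$ over a window is $O(\eps\delta^{16})$. Its average over an interval of length at least $\delta^{16}$ is $O(\eps h)$. So the average of $\sd_t^2$ is $O(h\delta^{16}+\delta^{72}/h)=O(\delta^{44})$.

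At a point of $\supp\nu$, \eqref{eq:opt} gives $\Gamma\lesssim\eps h^2$ within distance $h$, and so $|g|\lesssim\eps h$ there. The same bound on $\sd_t^2$ follows. This proves (b). At regular points, $\eps|Q_t-t|\lesssim|g(t)|+\eps\sd_t^2$. Monotonicity of $Q_t$ completes (a).

For the first bound in (c), $\mu_0$ contributes $O(\eta\eps\ell\delta^{44})$. For $\nu$, use \eqref{eq:block} with $l\lesssim\ell$ and $X\gtrsim\eta\eps$. For the second bound, $\mu_0$ contributes $O(L\eps\delta^{25})$, by the Cauchy--Schwarz inequality, \eqref{eq:B} and Lemma~\ref{lem:conc}. The levels below $X_0$ contribute at most $X_0\lesssim\eps\delta^{25}$. By \eqref{eq:block} and $w\ge b$, a block contributes at most
\[
CL_X\bigl((N\theta b)^{-1/2}+X^{1/3}(N\theta b)^{-1/3}\bigr)\lesssim L_X\eps\bigl(\delta^{24}+(X/\eps)^{1/3}\delta^{16}\bigr).
\]
Summing over $X\le x(\frac14)$ finishes the proof.
\end{proof}

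\subsection{Ward identities}\label{app:ward}

For a replica $c$ that leaves replica $1$ at time $v$, write $k'_{1c}=\partial_Rk(R_{1c},v)$ and $D_{1c}=1-R_{1c}$. Let $C^1_v$ be the conditional covariance of $\hat\sigma$. For $v\le t$, put
\[
\Xi(v,t)=\E\ip{\hat\sigma^c}{A^1_t\hat\sigma^c},
\]
where $c$ leaves at time $v$ the path on which $A^1_t$ is evaluated.

By \eqref{eq:hess}, $A^1_t$ is a matrix supermartingale. By It\^o's formula, $C^1_v\succeq cN\theta\eps\int_{t-h}^t\E[(A^1_u)^2\mid\cF_v]\,du$ if $t-h\ge\max(v,\frac14)$. Also $\E\ip{\hat\sigma^c}{C^1_v\hat\sigma^c}\le\sd_v^2$. Averaging over $u\in[t-h,t]$ and using the Cauchy--Schwarz inequality, we get
\begin{equation}\label{eq:Xi1}
\Xi(v,t)\lesssim\eps\delta^{37}h^{-1/2}\sd_v\qquad(t-h\ge\max(v,\tfrac14)).
\end{equation}
Now let $t\ge\frac12$, $v\ge t-2\ell$ and $s=\max(1-t,\ell)$. Choose a regular $t'\in[t-3\ell,t-2\ell]$, and split $\hat\sigma^c$ into $\E[\hat\sigma\mid\cF_{t'}]$ and the rest. The first part is bounded by \eqref{eq:Xi1} with $h=\ell$. The squared length of the second part is $O(s)$ in $L^2$. Thus
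\begin{equation}\label{eq:Xi2}
\Xi(v,t)\lesssim\eps\delta^{52}+s\,\ha_t\qquad(t-2\ell\le v\le t).
\end{equation}

For an interval $J\subset[\frac14,1]$ of length $\asymp\ell$, let $\ip z\sigma$ be the linear part of the increment of $Z$ over $J$. Its entries have untilted variance $\upsilon=\theta\int_Jw$. Let $\Pi=\ip z\sigma/(N\upsilon)$, and let $\omega(v)$ be the fraction of $\upsilon$ accumulated by time $v$. By \eqref{eq:subg} and \eqref{eq:ibp},
\begin{equation}\label{eq:Pi}
\Var\Pi\le\frac1{N\upsilon}\lesssim\eps^2\delta^{60},\qquad \Var r\lesssim\frac1N,\qquad \E[\Pi\,O]=\sum_c\omega(t_{1c})\E[R_{1c}O],
\end{equation}
where $t_{1c}$ is the branching time.

\begin{proof}[Proof of Lemma~\ref{lem:W1}]
By \eqref{eq:ibp}, each homogeneous part of $Z_1(\sigma)$ has nonnegative mean. So $N\bar r\ge\E Z_1(\sigma)\ge\E\Psi_1\ge G_\theta\gtrsim N$.

The quadratic part has mean $N(\frac12-\theta b)(\lambda+\int\E(1-R_v^2)\,d\mu)$. This is $O(N)$ by Gaussian concentration, since this part belongs to $Z_0$, which is tilted only by $e^{\lambda\Psi_0}$. Restricting the integral to times below a regular point near $2/5$ shows that $x\lesssim1$ there. For later times, use $1-R\lesssim1-R^2+(R-v)^2$. We get $\int d_v\,d\mu\lesssim1$, and hence $\chi\lesssim1$.

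Let $\sigma^1,\sigma^2$ branch at $t$, and put $S=R_{12}$. Apply the divergence theorem in $\sigma^1$ to the tangent field $\sigma^2-S\sigma^1$. Then use \eqref{eq:ibp} and symmetrize:
\begin{equation}\label{eq:ward1}
\E[r(1-S)]=\frac12\sum_c\E(k'_{1c}-k'_{2c})(R_{1c}-R_{2c})+O(1/\beta).
\end{equation}
The left side is $\bar rd_t+O(N^{-1/2}\sd_t)$.

The fork contributes $O(x(t-)\sd_t^2)$. A replica leaving at $v<t$ contributes $O(\E\ip{\hat\sigma^c}{C^1_t\hat\sigma^c})$, which is bounded both by $C\sd_v^2$ and by $C\Xi(v,t)/x(t)$. We use the first bound for $v>\frac14$. For $v\le\frac14$ we use the second, with \eqref{eq:Xi1}, Lemma~\ref{lem:local}(c) and $x(t)\gtrsim\max(\eta\eps,x(\frac14))$. The total is $O(\cS+L\eps\delta^{52})$.

The two branches contribute equally. If $c$ leaves branch $1$ at $v\ge t$, then $(R_{1c},R_{2c})$ has the law of $(R_{1c},S)$. So their total is
\begin{equation}\label{eq:branch}
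x(t-)\E[f(S,t)(1-S)]+\int_{[t,1]}\E\bigl[f(R_{1c},v)(1-S)+(k'_{1c}-\partial_Rk(S,t))D_{1c}\bigr]d\mu(v).
\end{equation}
We replace $R_{1c}$ by $Q_v$ and $S$ by $Q_t$. For this, note that
\begin{equation}\label{eq:fexp}
f(R,v)=f(Q_v,v)+\partial_R^2k(1,1)(Q_v-R)+O\bigl(\eps(d_v+1-v)|R-Q_v|+\eps(R-Q_v)^2\bigr).
\end{equation}
The error of the replacement is therefore $O((\eps+x(t-)+\cA(t))\sd_t^2+\cS)$, plus two terms of the form $\int_{[t,1]}\E[\phi(S)D_{1c}]\,d\mu$, with $\phi$ Lipschitz and $\E\phi(S)=0$.

To bound such a term, use \eqref{eq:Pi} with $J=[t-\ell,t]$ and $O=\phi(S)$. Branch $1$ gives exactly this term. Branch $2$ together with the fork gives
\[
O(x(t-)\sd_t^2)+\int_{[t,1]}\E[\phi(S)(S-R_{1c})]\,d\mu=O\bigl(x(t-)\sd_t^2+\Xi(t,t)\bigr).
\]
Here $c$ leaves branch $2$, and we symmetrized in $2,c$ and used \eqref{eq:hess}. Replicas leaving during $J$ give $O(\sd_t\sqrt{x(t-)\cS})$. The left side of \eqref{eq:Pi} is $O(\eps\delta^{30}\sd_t)$. By \eqref{eq:Xi2}, all these errors are bounded by the right side of \eqref{eq:W1}.

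After the replacement, \eqref{eq:branch} equals
\[
\bar rd_t-F(Q_t)+\theta\,\partial_RB(Q_t,t)\chi(Q_t)+\theta\int_{[t,1]}\partial_RB(Q_v,v)(Q_v-Q_t)\,d\mu .
\]
We have $|\partial_RB(Q_v,v)|\lesssim|g(v)|+\eps\E(R_v-v)^2$, and $g=0$ on $\supp\nu$. So the last term is $O(\eps\delta^{29}s^{3/2}+\cS)=O(\eps\delta^6s^3)$. Finally, $\partial_RB(Q_t,t)$ is a multiple of $\kappa_t(Q_t)-\kappa_t(t)=g(t)+O(\eps\sd_t^2)$, by a factor $\asymp1$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:W2}]
Take $J=I$. Apply the divergence theorem to the tangential part of $z$, and then integrate by parts in $Z$. Differentiating $z$ itself gives the term $1$, so
\[
\E[r\Pi]=1+\sum_c\E\Bigl[k'_{1c}\frac{\ip z{\sigma^c}}{N\upsilon}\Bigr]+O(1/\beta).
\]
For $c$ leaving at $v$, split $z=z_{\le v}+z_{>v}$. The first part is shared by the two replicas, so in it $\sigma^c$ may be exchanged with $\sigma^1$. Write $\Pi_v=\ip{z_{\le v}}{\sigma^1}/(N\upsilon)$, $x_v=\int_{u\le v}x\,d\omega$ and $\bar x=\int x\,d\omega$. For the second part, \eqref{eq:ibp} and \eqref{eq:hess} give
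\[
(\bar x-x_v)\E[k'_{1c}R_{1c}]+O\Bigl(\int_{u>v}\Xi(v,u)\,d\omega(u)\Bigr).
\]

We integrate this error against $d\mu(v)$, using \eqref{eq:Xi1}, \eqref{eq:Xi2} and Lemma~\ref{lem:local}.
\begin{itemize}
\item The range $v\le\frac14$ gives $O(\eps\delta^{37}\cdot L\eps\delta^{16})$.
\item The range $\frac14<v\le u-\ell$ gives $O(\eps\delta^{30}\sqrt{\eps\cS})$.
\item The range $u-\ell<v<u$ gives $O(\eps\ell\cdot\eps\delta^{51})$.
\end{itemize}
The total is $O(L\eps^2\delta^{53})$.

We have $\sum_c\E k'_{1c}R_{1c}=\bar r$, $\E\Pi_v-x_v=\int_{u\le v}\hat\chi_u\,d\omega$, and $\Cov(r,\Pi)=O(\eps^2\delta^{69})$. Now write $k'_{1c}=\xi'(1)-f(R_{1c},v)$. The constant $\xi'(1)$ contributes nothing. Indeed, for each $u$, the replicas leaving after $u$, together with replica $1$, satisfy $\sum_c(\hat\chi_u+x(u)\E D_{1c})=0$. Therefore
\begin{equation}\label{eq:ward2}
\bar r\int\hat\chi_u\,d\omega=1+\int_{v\ge\inf I}\E\bigl[f(R_{1c},v)(\Pi_v-x_v+x_vD_{1c})\bigr]d\mu(v)+O(L\eps^2\delta^{53}).
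\end{equation}
Replacing $R_{1c}$ and $\Pi_v$ by their means gives the expression in the lemma. By Lemma~\ref{lem:local}(c), this costs $O(L\eps^2\delta^{58})$ plus $\int\Cov(f,\Pi_v)\,d\mu$.

In the last integral we may replace $\Pi_v$ by $\omega(v)\Pi$, at the cost $\eps\delta^{30}\int_I\sd_v\,d\mu=O(L\eps^2\delta^{66})$. We then use \eqref{eq:fexp}. For the linear term, integration by parts in $\E\Pi^2$ gives
\[
\int\omega(v)\Cov(D_{1c},\Pi)\,d\mu=\Var\Pi-\frac1{N\upsilon}=O(\eps^2\delta^{60}).
\]
The first remainder in \eqref{eq:fexp} contributes $O(\eps^2\delta^{60})$, by the Cauchy--Schwarz inequality and Lemma~\ref{lem:local}. The second contributes $O(\eps\int\sd_v^2\,d\mu)=O(L\eps^2\delta^{58})$ on the event $|\Pi-\E\Pi|\le1$. By \eqref{eq:subg}, the complementary event has probability at most $2e^{-N\upsilon/2}\le e^{-\sqrt N}$, and it is negligible.
\end{proof}

\begin{thebibliography}{99}
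\bibitem{AL} P.~M. Aronow and P.~Lopatto, Quantitative Parisi formulas and fluctuations in the Sherrington--Kirkpatrick model, arXiv:2609.09103.
\bibitem{AC} A.~Auffinger and W.-K. Chen, The Parisi formula has a unique minimizer, \emph{Comm. Math. Phys.} 335 (2015).
\bibitem{BCLW} J.~Baik, E.~Collins-Woodfin, P.~Le Doussal and H.~Wu, Spherical spin glass model with external field, arXiv:2010.06123.
\bibitem{BaL} J.~Baik and J.~O. Lee, Fluctuations of the free energy of the spherical Sherrington--Kirkpatrick model, \emph{J. Stat. Phys.} 165 (2016).
\bibitem{BrL} H.~J. Brascamp and E.~H. Lieb, On extensions of the Brunn--Minkowski and Pr\'ekopa--Leindler theorems, \emph{J. Funct. Anal.} 22 (1976).
\bibitem{ChS} W.-K. Chen and A.~Sen, Parisi formula, disorder chaos and fluctuation for the ground state energy in the spherical mixed $p$-spin models, \emph{Comm. Math. Phys.} 350 (2017).
\bibitem{CS} A.~Crisanti and H.-J. Sommers, The spherical $p$-spin interaction spin glass model: the statics, \emph{Z. Phys. B} 87 (1992).
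\bibitem{FR} P.~J. Forrester and E.~M. Rains, Interrelationships between orthogonal, unitary and symplectic matrix ensembles, in \emph{Random Matrix Models and Their Applications}, MSRI Publ. 40 (2001).
\bibitem{GT} F.~G\"otze and A.~Tikhomirov, The rate of convergence for spectra of GUE and LUE matrix ensembles, \emph{Cent. Eur. J. Math.} 3 (2005).
\bibitem{Gu} F.~Guerra, Broken replica symmetry bounds in the mean field spin glass model, \emph{Comm. Math. Phys.} 233 (2003).
\bibitem{HS} B.~Huang and M.~Sellke, A constructive proof of the spherical Parisi formula, arXiv:2311.15495.
\bibitem{JT} A.~Jagannath and I.~Tobasco, Low temperature asymptotics of spherical mean field spin glasses, \emph{Comm. Math. Phys.} 352 (2017).
\bibitem{KR} S.~Karlin and Y.~Rinott, Classes of orderings of measures and related correlation inequalities I, \emph{J. Multivariate Anal.} 10 (1980).
\bibitem{KTJ} J.~M. Kosterlitz, D.~J. Thouless and R.~C. Jones, Spherical model of a spin-glass, \emph{Phys. Rev. Lett.} 36 (1976).
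\bibitem{LFD} B.~Lacroix-A-Chez-Toine, Y.~V. Fyodorov and P.~Le Doussal, Replica-symmetry breaking transitions in the large deviations of the ground-state of a spherical spin-glass, arXiv:2306.11927.
\bibitem{LL} J.~O. Lee and S.~Lee, Free energy fluctuation of soft spherical Sherrington--Kirkpatrick model, arXiv:2609.17971.
\bibitem{O1} OpenAI, The low-temperature Sherrington--Kirkpatrick fluctuation scale, preprint (2026), github.com/openai/math.
\bibitem{O2} OpenAI, The low-temperature Sherrington--Kirkpatrick free-energy limiting law, preprint (2026), github.com/openai/math.
\bibitem{PV} G.~Paouris and P.~Valettas, A Gaussian small deviation inequality for convex functions, \emph{Ann. Probab.} 46 (2018).
\bibitem{RRV} J.~Ram\'irez, B.~Rider and B.~Vir\'ag, Beta ensembles, stochastic Airy spectrum, and a diffusion, \emph{J. Amer. Math. Soc.} 24 (2011).
\bibitem{Su} E.~Subag, Following the ground states of full-RSB spherical spin glasses, \emph{Comm. Pure Appl. Math.} 74 (2021).
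\bibitem{SZ} E.~Subag and O.~Zeitouni, The extremal process of critical points of the pure $p$-spin spherical spin glass model, \emph{Probab. Theory Related Fields} 168 (2017).
\bibitem{Tal} M.~Talagrand, Free energy of the spherical mean field model, \emph{Probab. Theory Related Fields} 134 (2006).
\bibitem{Vi} R.~A. Vitale, Some comparisons for Gaussian processes, \emph{Proc. Amer. Math. Soc.} 128 (2000).
\end{thebibliography}

\end{document}
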